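\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\overline{\mathbb{F}}_{p}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\mingen}{\mu_{DTC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Fixed points and the rank of the fundamental group]
{The rank of the fundamental group does not bound the number of symplectic fixed points}
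\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R17; Secondary 53D40, 57R70, 14D05}

\begin{abstract}
For every finite group $G$, we construct a closed symplectic $10$-manifold with fundamental group $G$ and a nondegenerate Hamiltonian diffeomorphism whose number of fixed points is controlled by the homology of $G$ in degrees at most $2$.

As a consequence, the number of fixed points can stay bounded while the minimal number of generators of the fundamental group tends to infinity. This answers a question of Arnold in the negative. The same holds for non-Hamiltonian isotopies and the Novikov fundamental group of their flux.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,\omega)$ be a closed connected symplectic manifold, and $\phi$ a Hamiltonian diffeomorphism of $M$. We call $\phi$ nondegenerate if $1$ is not an eigenvalue of $d\phi$ at any fixed point.

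When $\phi$ is generated by a small Morse function, its fixed points are the critical points of that function, and Morse theory constrains their number in two ways. There are enough of them to generate the homology of $M$, and enough to present its fundamental group.

The first constraint survives for every nondegenerate $\phi$, with coefficients in any field. This is the homological Arnold conjecture, proved in a series of works going from \cite{Floer} to \cite{AB,BX}. As for the second one, Ono and Pajitnov \cite{OP} report that Arnold asked in 1997 whether
\begin{equation}\label{eq:Arnold}
\sharp\Fix(\phi)\geq D(\pi_1(M)),
\end{equation}
where $D(G)$ is the least total number of generators and relations in a presentation of $G$. They also state the weaker conjecture
\begin{equation}\label{eq:OP}
\sharp\Fix(\phi)\geq d(\pi_1(M)),
\end{equation}
where the rank $d(G)$ is the least number of generators of $G$. They prove \eqref{eq:OP} for weakly monotone manifolds whose fundamental group is finite and either simple or solvable. On monotone or symplectically aspherical manifolds, Barraud \cite{Barraud} obtains a version of \eqref{eq:OP} in which the fixed points are weighted by multiplicities coming from Floer moduli spaces.

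\medskip

The question has a counterpart for symplectic isotopies whose flux $u\in H^1(M;\R)$ is not zero. Homology is then replaced by Novikov homology \cite{LO}. The fundamental group is replaced by the Novikov fundamental group $\pi_1(\tilde M,u)$ of Barraud, Gadbled, Golovko and L\^e \cite{BGGL}. Its number $\mingen$ of generators up to deck transformations and completion is a lower bound for the number of index $1$ zeros of Morse $1$-forms in the class $u$. On monotone manifolds and for small flux, this group is again generated by Floer moduli spaces \cite{BG}.

\medskip

We show that neither $d$ nor $\mingen$ gives any growing lower bound for the number of fixed points. For a finite group $G$, let
$$
\beta(G)=\max_V\ \frac{\dim H_0(G;V)+\dim H_1(G;V)+\dim H_2(G;V)}{\dim V}\ \geq 1,
$$
where $V$ runs over the simple $\Fp[G]$-modules for all primes $p$.

\begin{theorem}\label{thm:main}
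There is a universal constant $\kappa$ with the following property. Every finite group $G$ is the fundamental group of a closed symplectic $10$-manifold carrying a nondegenerate Hamiltonian diffeomorphism $\phi$ such that
$$
\sharp\Fix(\phi)\leq\kappa\,\beta(G).
$$
\end{theorem}

\begin{remark}
The number $\beta(G)$ is the bound that homology predicts. Indeed, if $\pi_1(M)=G$, then $H_i(M;V)$ surjects onto $H_i(G;V)$ for $i\leq2$. Floer homology with local coefficients \cite[Section 2]{OP} therefore gives $\sharp\Fix(\phi)\geq\beta(G)$ on weakly monotone manifolds. If $G$ is a $p$-group, the maximum is attained at the trivial module, and this inequality holds on all closed symplectic manifolds by \cite{AB}. For $p$-groups, Theorem \ref{thm:main} is thus optimal up to the value of $\kappa$.
\end{remark}

On the direct powers of the fundamental group of the Poincar\'e sphere, $\beta$ is at most $4$ while $d$ is unbounded. This leads to the following two statements.

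\begin{theorem}\label{thm:Arnold}
For every $n$, there is a closed symplectic $10$-manifold $M$ with $d(\pi_1(M))\geq n$ and a nondegenerate Hamiltonian diffeomorphism of $M$ with at most $4\kappa$ fixed points.
\end{theorem}

In particular, \eqref{eq:Arnold} and \eqref{eq:OP} are false. They remain false if the right hand side is replaced by any function tending to infinity of $d(\pi_1(M))$, of $D(\pi_1(M))$, or of the minimal number of critical points of a Morse function on $M$.

\begin{theorem}\label{thm:Novikov}
For every $n$, there is a closed symplectic $10$-manifold $M$ and a nonzero class $u\in H^1(M;\Z)$, with minimal integration cover $\tilde M$, such that
\begin{enumerate}
\item $\mingen(\pi_1(\tilde M,u))\geq n$,
\item for every small $t>0$, there is a symplectic isotopy of flux $tu$ whose time one map is nondegenerate and has at most $4\kappa$ fixed points.
\end{enumerate}
\end{theorem}

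To prove the first point, we establish a Grushko formula for $\mingen$ that was expected in \cite{BGGL} (Proposition \ref{prop:Grushko}).

\begin{remark}
Products with complex projective spaces give examples in every even dimension above $10$, with a constant depending on the dimension. We make no claim in dimension less than $10$, nor for monotone or symplectically aspherical manifolds.
\end{remark}

\medskip

The gap between the rank of a group and its homological invariants goes back to Cossey, Gruenberg and Kov\'acs \cite{CGK}. Its relevance to functions quadratic at infinity is discussed by Eliashberg and Gromov \cite{EG}. Damian \cite{Damian} used it to show that such functions may have fewer critical points than any Morse function on the manifold itself. On symplectically aspherical manifolds, their minimal number of critical points is a lower bound for $\sharp\Fix(\phi)$ \cite{DRG}.

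The closest earlier work is the preprint \cite{OAI}, which disproves the form of the Arnold conjecture involving the Morse number. There, a function quadratic at infinity on a symplectic $4$-manifold $X$ with $\pi_1(X)=A_5^N$ is turned into a Hamiltonian diffeomorphism of $X\times(\Sph^2)^4$ with $16(\chi(X)+8)$ fixed points. This passage from functions to diffeomorphisms is also the last step of our proof (Lemma \ref{lem:spheres}). However, $\chi(X)\geq N+2$, so that the count of \cite{OAI} is unbounded and always exceeds $d(\pi_1(X))$. Other recent counterexamples to strong forms of the Arnold conjecture are simply connected \cite{OAI2} or have degenerate fixed points \cite{Jiao,BK}.

The difficulty with \eqref{eq:OP} lies in the manifold rather than in the diffeomorphism. A counterexample must have total Betti number smaller than the rank of its fundamental group, whereas the usual ways of prescribing the fundamental group of a symplectic manifold \cite{Serre,Gompf} create a large amount of homology. We remove this homology by taking a mapping torus. The fiber is a projective surface $S$ with fundamental group $G$. The monodromy acts trivially on $G$, and has only small eigenspaces on $H_2(S;V)$, for all $V$ in all positive characteristics at once. The existence of such a monodromy is the main point of the paper. Its proof adapts to the ring $\Z[G]$ some of the methods of Ebeling \cite{Ebeling} and Beauville \cite{Beauville}, and combines them with a sieve.

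\medskip

Section \ref{sec:vanishing} describes the vanishing cycles in the universal cover of $S$, and Section \ref{sec:eigen} selects the monodromy. The symplectic manifolds are built in Section \ref{sec:six} and the diffeomorphisms in Section \ref{sec:fixed}, which ends with the proof of Theorem \ref{thm:main}. The last section contains the examples and the proofs of Theorems \ref{thm:Arnold} and \ref{thm:Novikov}.

\section{Equivariant vanishing cycles}\label{sec:vanishing}

\subsection{Vanishing modules}

Fix a finite group $G$, and let $A=\Z[G]$ with the involution $\bar g=g^{-1}$. A hermitian form on a left $A$-module is a biadditive $A$-valued map such that
$$
\ip{ax}{by}=a\ip xy\bar b,\qquad \ip yx=\overline{\ip xy}.
$$
It is nondegenerate if its radical is zero. A \emph{root} is a vector $\delta$ with $\ip\delta\delta=-2$, and it defines an isometry $r_\delta(x)=x+\ip x\delta\delta$. A \emph{hyperbolic family} is a family $(e_i,f_i)$ such that $\ip{e_i}{f_i}=\ip{f_i}{e_i}=1$ and all other products vanish.

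\begin{definition}\label{def:complete}
A complete vanishing module is a finitely generated $A$-module $P$, with a nondegenerate hermitian form and a set $\Delta$ of roots, such that the following holds for the group $\Gamma$ generated by the $r_\delta$, $\delta\in\Delta$.
\begin{enumerate}
\item[(V1)] For each $\delta\in\Delta$, the orbit $\Gamma\delta$ generates the $A$-module $P$.
\item[(V2)] There is a hyperbolic family $(e_i,f_i)_{1\leq i\leq4}$ such that all the roots in its $\Z$-span belong to $\Delta$.
\item[(V3)] For each $g\in G$, some element of $\Gamma$ fixes $e_1$ and maps $e_3$ to $ge_3$.
\end{enumerate}
\end{definition}

Let $k$ be a field and $V$ a finite dimensional right $k[G]$-module. The formula $\ip{v\otimes x}{y}=v\ip xy$ pairs $V\otimes_AP$ with $P$, and we let
$$
P_V=(V\otimes_AP)\big/\{\xi\ ;\ \ip\xi y=0\text{ for all }y\in P\}.
$$
The group $\Gamma$ acts on this vector space.

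\subsection{A linear system}\label{sec:system}

By the Godeaux--Serre construction \cite{Serre}, $G$ acts freely on some smooth complex complete intersection of dimension $3$. Let $X_0$ be the quotient, and $X$ the blow-up of $X_0$ at one point, with exceptional plane $\Xi$. Then $\pi_1(X)=\pi_1(X\setminus\Xi)=G$. If $\tilde X$ is the universal cover, the $A$-module $H_2(\tilde X)\simeq\Z\oplus A$ has two generators.

Let $L_0$ be the pullback to $X$ of a very ample line bundle on $X_0$. For $l$ large, $L'=L_0^{l}(-4\Xi)$ is very ample, and every quartic form on $\Xi$ is the restriction of a section of $L'$. The bundle $L=L'\otimes L_0^{10}$ then has the following properties.
\begin{enumerate}
\item[(L1)] It is very ample, and $H^0(X,L)\to H^0(\Xi,\mathcal O(4))$ is onto.
\item[(L2)] The $4$-jets of a section at two distinct points of $X\setminus\Xi$ can be prescribed arbitrarily.
\item[(L3)] There is a closed coordinate ball $\Ball\subset X\setminus\Xi$, and a trivialization of $L$ over $\Ball$, in which every polynomial of degree at most $10$ extends to a global section.
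\end{enumerate}
Property (L2) holds because polynomials of degree $9$ separate $4$-jets at two points. For (L3), take coordinates $z_i=\sigma_i/\sigma_0$, where the $\sigma_i$ are sections of $L_0$, and trivialize $L$ by $\sigma'\sigma_0^{10}$, where $\sigma'$ is a section of $L'$.

Let $\cU\subset H^0(X,L)$ be the set of sections transverse to zero. Its complement is the cone over the dual variety. It is irreducible, and it is a hypersurface because (L3) provides a section with an ordinary double point. For $s\in\cU$, let $S_s$ be the zero set of $s$, and $\tilde S_s$ its preimage in $\tilde X$. We drop the index $s$ at the base point of $\cU$. By the Lefschetz theorem the pair $(X,S)$ is $2$-connected, so $\tilde S$ is the universal cover of $S$. The module $H_2(\tilde S)$ carries the hermitian form
$$
\ip xy=\sum_{g\in G}(x\cdot gy)\,g,
$$
and $\pi_1(\cU)$ acts on it by $A$-linear isometries.

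Let $\hat\Delta\subset H_2(\tilde S)$ be the set of classes of all the oriented lifts of all the vanishing spheres of the linear system, and let $\hat P$ be their span. The lifts of a given sphere are disjoint, so these classes are roots. Picard--Lefschetz theory \cite{Lamotke}, applied to the pullback to $\tilde X$ of a Lefschetz pencil, gives the following facts.
\begin{itemize}
\item The monodromy group is generated by the $r_\delta$, $\delta\in\hat\Delta$. Here $r_\delta$ is the product of the usual reflections in the $|G|$ translates of $\delta$.
\item Since the discriminant is irreducible, this group is transitive on $\hat\Delta$ up to multiplication by $\pm G$.
\item The kernel of $H_2(\tilde S)\to H_2(\tilde X)$ is $\hat P$.
\end{itemize}
Let $P$ be the quotient of $\hat P$ by its radical, and $\Delta$ the image of $\hat\Delta$.

\begin{proposition}\label{prop:complete}
The pair $(P,\Delta)$ is a complete vanishing module.
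\end{proposition}

The proof uses a theorem of Ebeling (\cite{Ebeling}, see also \cite[Theorem 34]{EbelingSurvey}): \emph{if an isolated hypersurface singularity in $\CC^3$ is not a hyperbolic singularity $T_{p,q,r}$, then every vector of square $-2$ in its Milnor lattice which has product $1$ with some other vector is a vanishing cycle.}

\begin{proof}
Property (V1) has just been observed. Since $\cU$ is connected, we may check (V2) and (V3) at a base point of our choice. Write $h_d=z_1^d+z_2^d+z_3^d$, and fix a lift of $\Ball$ to $\tilde X$.

\smallskip
\emph{One large singularity.} By (L3), $h_{10}$ is a section of $L$. Let $\mathcal N$ be a small ball around it in $H^0(X,L)$. For $s\in\mathcal N\cap\cU$, the surface $S_s\cap\Ball$ is a Milnor fiber of $h_{10}$. The chosen lift gives a map
\begin{equation}\label{eq:Milnor}
H_2(S_s\cap\Ball)\to H_2(\tilde S_s),
\end{equation}
under which hermitian products pull back to the usual intersection numbers. This map sends the vanishing cycles of the singularity to lifted vanishing cycles of the linear system. As $\mathcal N\cap\cU$ is connected, it is enough to see this for one $s$. If $s$ and $s'$ are generic sections close to $h_{10}$ and $1$, they span a Lefschetz pencil, and $s/s'$ restricts on $\Ball$ to a Morsification of $h_{10}$. Its vanishing cycles are vanishing cycles of the pencil, as required.

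\smallskip
\emph{Two small singularities.} A \emph{frame} consists of a point $x\in X\setminus\Xi$, a lift of $x$ to $\tilde X$, and complex bases of $T_xX$ and $L_x$. The group $G$ acts on frames by changing the lift. A section is \emph{adapted} to the frame if it vanishes to order $4$ at $x$, with leading term $h_4$ in these bases.

Choose a polynomial $h$, equal to $h_{10}$ plus terms of degree at most $9$, whose $4$-jets at two points $p_1,p_2\in\CC^3$ are $h_4(z-p_i)$. For small $\rho>0$, the section $s_0=\rho^{10}h(z/\rho)$ belongs to $\mathcal N$. It is adapted to two frames $\varphi_1,\varphi_2$ located in the interior of the chosen lift of $\Ball$.

The pairs of frames over distinct points of $X$ form a connected complex manifold. Given $g\in G$, join $(\varphi_1,\varphi_2)$ to $(\varphi_1,g\varphi_2)$ by a path $(\varphi_{1,t},\varphi_{2,t})_{t\in[0,1]}$. By (L2), the sections adapted to both frames form an affine bundle along this path, with the same fiber at both ends. We can therefore choose a loop $(s_t)$ of adapted sections based at $s_0$. Similarly, we choose a loop $(s'_t)$ of sections with value $1$ in both frames, with $s'_0$ independent of $g$.

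Using a metric on $X$ and a connection on $L$, each frame determines smooth local coordinates $\zeta$ and a local trivialization. In these,
$$
\tau^{-4}(s_t-\tau^4s'_t)(\tau\zeta)\longrightarrow h_4(\zeta)-1\qquad(\tau\to0)
$$
in the $C^1$ topology on compact sets, uniformly in $t$. Let $\Phi$ be the intersection of $\{h_4=1\}$ with a large ball. For small $\tau$, normal projection gives two disjoint embeddings $\iota_{1,t},\iota_{2,t}$ of $\Phi$ in the lifted zero set of $s_t-\tau^4s'_t$. They are continuous in $t$ and satisfy
\begin{equation}\label{eq:loop}
\iota_{1,1}=\iota_{1,0},\qquad\iota_{2,1}=g\,\iota_{2,0}.
\end{equation}
This persists under small perturbations of the loop of sections. We fix one $\tau$ for all $g$. Since the discriminant has real codimension $2$, we can perturb these loops into loops in $\cU$ with a common base point $s\in\mathcal N$.

\smallskip
\emph{Conclusion.} The affine surface $\{h_4=1\}$ is the complement of a smooth hyperplane section in a quartic K3 surface. Hence $H_2(\Phi)$ maps onto the primitive lattice of the latter, and contains two orthogonal unimodular hyperbolic planes. Let $(e_1,f_1,e_2,f_2)$ and $(e_3,f_3,e_4,f_4)$ be the images of their standard basis under $\iota_{1,0}$ and $\iota_{2,0}$. These classes come from $H_2(S_s\cap\Ball)$, where they span a unimodular sublattice. A vector of square $-2$ in this sublattice is primitive, so it has product $1$ with some vector. Ebeling's theorem and \eqref{eq:Milnor} now give (V2), and \eqref{eq:loop} gives (V3).
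\end{proof}

\subsection{Twisted homology}

The space $P_V$ accounts for most of $H_2(S;V)$.

\begin{lemma}\label{lem:subquotient}
The representation $P_V$ of $\pi_1(\cU)$ is a subquotient of $H_2(S;V)$, and
$$
\dim H_2(S;V)-\dim P_V\leq\dim H_2(G;V)+\dim H_2(G;V^*)+4\dim V.
$$
\end{lemma}

\begin{proof}
As $(X,S)$ is $2$-connected, $H_3(X,S;V)=V\otimes_AH_3(\tilde X,\tilde S)$. Hence the kernel $I_V$ of the surjection $H_2(S;V)\to H_2(X;V)$ is the image of $V\otimes_A\hat P$. The intersection pairing between $H_2(S;V)$ and $H_2(S;V^*)$ is perfect, and its value on the images of $v\otimes x$ and $v^*\otimes y$ is $v^*(v\ip xy)$. Therefore
$$
P_V=I_V/(I_V\cap I_{V^*}^{\perp}),
$$
and the difference of dimensions is at most $\dim H_2(X;V)+\dim H_2(X;V^*)$. We conclude with the exact sequence
$$
V\otimes_AH_2(\tilde X)\to H_2(X;V)\to H_2(G;V)\to0,
$$
whose first term has dimension at most $2\dim V$.
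\end{proof}

\section{A monodromy with small eigenspaces}\label{sec:eigen}

This section is purely algebraic, and proves the following statement.

\begin{theorem}\label{thm:eigen}
Let $(P,\Delta)$ be a complete vanishing module. There is an element $\psi\in\Gamma$ such that, for every prime $p$ and every simple $\Fp[G]$-module $V$, all the eigenspaces of $\psi$ on $P_V$ have dimension at most $8\dim V$.
\end{theorem}

We first treat finitely many primes, and then all of them.

\subsection{Eichler transformations}

The following formulas hold over any ring with involution (compare \cite{Bak}). If $\ip ee=\ip xe=0$ and $a+\bar a=\ip xx$, then
$$
E(e,x,a):z\mapsto z+\ip ze\,x-\ip zx\,e-\ip ze\,a\,e
$$
is an isometry. Conjugating it by an isometry $\gamma$ gives $E(\gamma e,\gamma x,a)$. Direct computations show that
\begin{align}
E(e,x,a)\,E(e,y,b)&=E(e,\,x+y,\,a+b+\ip yx),\label{eq:add}\\
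E(\bar ge,x,a)&=E(e,\,gx,\,ga\bar g)\quad\text{for }g\in G,\label{eq:scale}\\
r_\delta\, r_{\delta+e}&=E(e,-\delta,-1)\quad\text{for every root }\delta\perp e.\label{eq:refl}
\end{align}
For $v\in\{e_i,f_i\}$ and $w\in\{e_j,f_j\}$ with $i\neq j$, and for $c\in A$, we write $E_{v,w}(c)=E(v,cw,0)$. This is a homomorphism in $c$. Notice that $E_{f_i,e_j}(c)$ acts by
\begin{equation}\label{eq:linear}
e_i\mapsto e_i+ce_j,\qquad f_j\mapsto f_j-\bar cf_i,
\end{equation}
and fixes the rest of the hyperbolic family and its orthogonal complement.

\begin{lemma}\label{lem:elementary}
All the $E_{v,w}(c)$ belong to $\Gamma$.
\end{lemma}

\begin{proof}
Fix $v\in\{e_i,f_i\}$, and consider the $\Z$-span of the three other pairs. By \eqref{eq:add}, the vectors $x$ in this lattice such that $E(v,x,\frac12\ip xx)\in\Gamma$ form a subgroup. By (V2) and \eqref{eq:refl}, it contains all the roots. It thus contains $w$, which is the difference of the roots $w+e_l-f_l$ and $e_l-f_l$ for $l\neq i,j$. So $E_{v,w}(1)\in\Gamma$.

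Conjugating by the elements given by (V3), we get $E_{e_1,e_3}(g)\in\Gamma$ for all $g\in G$, hence $E_{e_1,e_3}(c)\in\Gamma$ for all $c\in A$. The $E_{f_i,e_j}(1)$ generate a copy of $SL_4(\Z)$, which contains the even permutations of the four pairs, and $r_{e_i-f_i}$ exchanges $e_i$ and $f_i$. Some element of $\Gamma$ therefore maps $(e_1,e_3)$ to $(v,w)$.
\end{proof}

The conjugates in $\Gamma$ of the $E_{v,w}(c)$ will be called \emph{elementary}. An elementary element has the form $1+N$, where the image of $N$ lies in a submodule with two generators, and $1+tN$ is elementary for all $t\in\Z$.

\subsection{Finitely many primes}

A \emph{block} is a ring $B=A/(\mathfrak m\cap\bar{\mathfrak m})$, where $\mathfrak m$ is a maximal two-sided ideal of $A$. It is either a matrix ring over a finite field, or a product of two such rings exchanged by the involution. Let $P_B$ be the quotient of $B\otimes_AP$ by the radical of its $B$-valued form. Let $\Gamma_B$ be the group of isometries of $P_B$ generated by the elementary elements. It is normalized by $\Gamma$.

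In $P_B$, let $H$ be the submodule spanned by the hyperbolic family, and let $U=Be_1\oplus Bf_1$. Both are orthogonal summands. For $x\in U^\perp$, define
$$
q(x)=\{a\in B\ ;\ a+\bar a=\ip xx\text{ and }E(e_1,x,a)\in\Gamma_B\}.
$$

\begin{lemma}\label{lem:q}
The set $\Lambda=q(0)$ is an additive subgroup of $B$, and each $q(x)$ is a coset of $\Lambda$. For $x,y\in H^\perp$ and $c\in B$, we have
\begin{equation}\label{eq:quadratic}
q(x+y)=q(x)+q(y)+\ip yx,\qquad c\,q(x)\,\bar c\subset q(cx).
\end{equation}
\end{lemma}

\begin{proof}
The main point is that $q(x)$ is never empty. By \eqref{eq:add}, the set $Q=\{x\in U^\perp\,;\,q(x)\neq\emptyset\}$ is an additive subgroup. It contains $Be_i$ and $Bf_i$ for $i\geq2$, so that
$$
P':=U\oplus Q=H\oplus(Q\cap H^\perp).
$$
Let $\mathcal E\subset\Gamma$ be the group generated by the transformations \eqref{eq:linear}. It preserves $H$ and fixes $H^\perp$ pointwise, so it preserves $P'$. By Whitehead's lemma, $\mathrm{diag}(\bar g,g)$ is a product of elementary matrices, so some element of $\mathcal E$ maps $e_1$ to $\bar ge_1$. Conjugating by it and using \eqref{eq:scale}, we obtain
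\begin{equation}\label{eq:qg}
g\,q(x)\,\bar g\subset q(gx)\qquad(x\in H^\perp,\ g\in G).
\end{equation}
In particular, $P'$ is a submodule.

Let $\delta\in\Delta$, and write its component in $H$ as $\sum a_ie_i+b_if_i$. The transformation \eqref{eq:linear} replaces $a_j$ by $a_j+a_ic$ and $b_i$ by $b_i-b_j\bar c$. For any $a,a'$ in a product $B$ of matrix rings over fields, there is some $c$ such that $(a'+ac)B=aB+a'B$. Two such operations thus bring any pair $(a,a')$ to the form $(0,a'')$. We use this to make $a_1=a_2=0$. We then make $b_1=0$ by operations involving only the indices $1$ and $2$, which keep $a_1=a_2=0$. We have found $\eta\in\mathcal E$ such that $\eta\delta$ is orthogonal to $U$ in $P_B$.

The reflection $r_{\eta\delta}$ fixes $e_1$ and $f_1$ in $P_B$ and normalizes $\Gamma_B$. Hence it preserves $Q$ and $P'$. It follows that $r_\delta=\eta^{-1}r_{\eta\delta}\eta$ preserves $P'$. The submodule $P'$ is therefore $\Gamma$-invariant. It contains $e_1-f_1$, so $P'=P_B$ by (V1), and $Q=U^\perp$.

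The statement on cosets and the first formula in \eqref{eq:quadratic} now follow from \eqref{eq:add}. The same identity shows that $q(be_2+f_2)$ contains both $b$ and $\bar b$, so $b-\bar b\in\Lambda$ for all $b\in B$. Finally, let $a\in q(x)$, and consider the set of $c\in B$ such that $ca\bar c\in q(cx)$. It contains the image of $G$ by \eqref{eq:qg}. It is closed under addition, because
$$
(c+c')a\overline{(c+c')}-\big(ca\bar c+c'a\overline{c'}+\ip{c'x}{cx}\big)=ca\overline{c'}-c'\bar a\bar c\in\Lambda.
$$
As $B$ is finite, this set is the whole of $B$.
\end{proof}

We now view $q$ as a map to $B/\Lambda$. Notice that $q(x)=0$ implies $\ip xx=0$. The next lemma is a form of the Witt decomposition over finite fields.

\begin{lemma}\label{lem:Witt}
Let $P'\subset H^\perp$ be a nondegenerate submodule that cannot be generated by $4$ elements. Then $P'$ contains vectors $e,f$ such that $q(e)=q(f)=0$ and $\ip ef=1$.
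\end{lemma}

\begin{proof}
If $B$ has two simple modules, they occur in $P'$ with the same multiplicity, since $P'$ is self-dual. In all cases $P'$ thus contains a copy of $B^4$.

Write $1=\epsilon_1+\dots+\epsilon_l$ as a sum of primitive orthogonal idempotents. We construct inductively $x_j\in\epsilon_jP'$ and $y_j\in\bar\epsilon_jP'$ such that
$$
q(x_j)=q(y_j)=0,\qquad\ip{x_j}{y_j}=\epsilon_j,
$$
and such that the modules $Bx_j+By_j$ are mutually orthogonal. These relations force $Bx_j+By_j$ to be nondegenerate and isomorphic to $B\epsilon_j\oplus B\bar\epsilon_j$. The vectors $e=\sum x_j$ and $f=\sum y_j$ will then have the required properties.

Let $\epsilon=\epsilon_j$, and let $P''$ be the orthogonal complement in $P'$ of the vectors already constructed. Let $r$ be the multiplicity of $B\epsilon$ in $B$. Its multiplicity in $P''$ is at least $4r-(2r-1)\geq3$. Hence, if the field $\epsilon B\epsilon$ has $p^n$ elements, then $\dim_{\F_p}\epsilon P''\geq3n$. By \eqref{eq:quadratic}, $q$ maps $\epsilon P''$ to the image of $\epsilon B\bar\epsilon$ in $B/\Lambda$, which has dimension at most $n$ over $\F_p$. Moreover, $q$ is given by polynomials of degree at most $2$ without constant term. The Chevalley--Warning theorem provides a nonzero $x\in\epsilon P''$ with $q(x)=0$.

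The set $\ip x{P''}$ is a nonzero right ideal contained in the minimal right ideal $\epsilon B$. So $\ip xy=\epsilon$ for some $y\in P''$, and we may replace $y$ by $\bar\epsilon y$. By \eqref{eq:quadratic}, $q(y)$ has a representative $a\in\bar\epsilon B\epsilon$, and $q(y-ax)=a-a\epsilon=0$. We take $x_j=x$ and $y_j=y-ax$.
\end{proof}

\begin{proposition}\label{prop:local}
Given finitely many blocks, there is a product $\psi$ of elementary elements such that, for each of these blocks $B$, the $B[\psi]$-module $P_B$ is generated by $6$ elements.
\end{proposition}

\begin{proof}
Consider first a single block. By Lemma \ref{lem:Witt}, our hyperbolic family extends in $P_B$ to a hyperbolic family $(e_j,f_j)_{1\leq j\leq m}$ whose orthogonal complement has $4$ generators, with $q(e_j)=q(f_j)=0$ for $j\geq2$. The group $\Gamma_B$ contains $E(e_1,f_j,0)$ and $E(e_1,e_j,0)$ for $j\geq2$. Conjugating by $r_{e_1-f_1}$, we see that it contains $E(f_1,e_j,0)$ as well.

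The $E(e_1,f_j,0)$ and $E(f_1,e_j,0)$ generate the image of $SL_m(\Z)$, acting on the $e_j$ in the standard way and on the $f_j$ in the dual way. Let $\psi$ correspond to a signed cyclic permutation matrix of determinant $1$. Then $P_B$ is generated over $B[\psi]$ by $e_1$, $f_1$ and four generators of the complement.

Now let $B_1,\dots,B_l$ be distinct blocks, and choose such a product $\psi_i$ for each of them. The map $A\to\prod B_i$ is onto. In each factor $\gamma E_{v,w}(c)\gamma^{-1}$ of $\psi_i$, we replace $c$ by an element with the same image in $B_i$ and with image $0$ in the other blocks. The action of $\psi_i$ on $P_{B_i}$ is unchanged, and its action on $P_{B_j}$ becomes trivial for $j\neq i$. We take $\psi=\psi_1\cdots\psi_l$.
\end{proof}

If $V$ is a simple $\Fp[G]$-module, then $A$ acts on $V$ through one of the finitely many blocks $B$ of characteristic $p$, and $P_V$ is a quotient of $V\otimes_BP_B$. If $y_1,\dots,y_6$ generate $P_B$ over $B[\psi]$, then for every $\lambda\in\Fp$ the cokernel of $\psi-\lambda$ on $P_V$ is spanned by the images of the $V\otimes y_i$. Therefore
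\begin{equation}\label{eq:six}
\dim\ker(\psi-\lambda\,|\,P_V)\leq6\dim V.
\end{equation}

\subsection{All primes at once}

The last step is a sieve of the kind introduced by Ekedahl \cite{Ekedahl}. It rests on the fact that the set to be avoided has codimension at least $2$.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
As the form is nondegenerate, $P$ is a free abelian group which embeds with finite index in its dual. Let $p_0$ be a prime dividing neither this index nor $|G|$. Then $P/p_0P$ is the product of the $P_B$ over the blocks of characteristic $p_0$. By Proposition \ref{prop:local}, there is a product $\psi_0$ of elementary elements such that $P/p_0P$ has six generators over $A[\psi_0]$. Their lifts generate an $A[\psi_0]$-submodule of finite index in $P$. Hence $\psi_0$ satisfies \eqref{eq:six} at all primes outside a finite set $\mathcal P$. A second application of Proposition \ref{prop:local} gives $\psi_1$, which satisfies \eqref{eq:six} at the primes in $\mathcal P$.

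List the elementary factors of $\psi_0$ and then those of $\psi_1$ as $1+N_1,\dots,1+N_m$, and let
$$
\Psi(x)=(1+x_1N_1)\cdots(1+x_mN_m).
$$
Then $\Psi(\Z^m)\subset\Gamma$, and $\psi_i=\Psi(x^i)$ for two points $x^0,x^1\in\Z^m$. For an algebraically closed field $k$ and $x\in k^m$, define
$$
\nu_k(x)=\max_{V,\lambda}\frac{\dim\ker(\Psi(x)-\lambda\,|\,P_V)}{\dim V},
$$
where $V$ runs over the simple $k[G]$-modules and $\lambda$ over $k$. This function has two properties.
\begin{enumerate}
\item[(a)] Changing one coordinate of $x$ changes $\nu_k(x)$ by at most $2$. Indeed, $N_j$ has rank at most $2\dim V$ on $P_V$.
\item[(b)] For each integer $c$, the condition $\nu_k(x)\leq c$ is a first order formula in the language of rings, independent of $k$. Indeed, simple modules have dimension at most $|G|$, and $P_V$ is the quotient of a power of $V$ by the kernel of the Gram matrix of a fixed generating set of $P$.
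\end{enumerate}
We will use (b) through the Lefschetz principle: a first order sentence holds in $\CC$ if and only if it holds in $\Fp$ for all but finitely many $p$. In particular, $\nu_\CC(x^0)\leq6$.

The sets $\mathcal Z_c=\{\nu_\CC>c\}\subset\CC^m$ are constructible. They are closed, because there are finitely many simple $\CC[G]$-modules and eigenvalues are locally bounded. They are thus algebraic, and $\mathcal Z_6\neq\CC^m$. We claim that $\mathcal Z_8$ has codimension at least $2$. Otherwise, it contains the zero set of a polynomial involving some variable $x_j$. The lines parallel to the $j$-th axis that meet this zero set have a dense union. By (a), they are contained in $\mathcal Z_6$, a contradiction.

The lines through $x^0$ that meet $\mathcal Z_8$ are therefore contained in a proper algebraic subset. The points $y\in\Z^m$ congruent to $x^1$ modulo all the primes in $\mathcal P$ are Zariski dense. So we can choose one of them such that the complex line $x(t)=x^0+t(y-x^0)$ avoids $\mathcal Z_8$. By (b), there is a finite set of primes $\mathcal P'\supset\mathcal P$ such that $\nu_{\Fp}(x(t))\leq8$ for all $t\in\Fp$ and all $p\notin\mathcal P'$.

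Choose an integer $t$ congruent to $1$ modulo the primes in $\mathcal P$, and to $0$ modulo those in $\mathcal P'\setminus\mathcal P$. Then $x(t)$ reduces to $x^1$ at the former and to $x^0$ at the latter. Hence $\nu_{\Fp}(x(t))\leq8$ for every $p$, and we take $\psi=\Psi(x(t))$.
\end{proof}

\section{Symplectic six-manifolds}\label{sec:six}

\subsection{The mapping torus}

We return to the linear system of Section \ref{sec:system}, and fix $\psi$ as in Theorem \ref{thm:eigen}. Let $\mathcal Q$ be the space of quartic forms on $\Xi$ that define smooth curves, and let $\cU'\subset\cU$ be the set of sections whose restriction to $\Xi$ lies in $\mathcal Q$. We may assume that the base point is in $\cU'$.

\begin{lemma}\label{lem:loop}
There is a smooth loop $(s_\theta)_{\theta\in\R/\Z}$ in $\cU'$ which has monodromy $\psi$ on $P$ and whose image in $\mathcal Q$ is contractible.
\end{lemma}

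\begin{proof}
By (L1), $\cU'$ is a Zariski open subset both of $\cU$ and of the product of $\mathcal Q$ with a vector space. So $\pi_1(\cU')$ surjects onto $\pi_1(\cU)$ and onto $\pi_1(\mathcal Q)$. It is enough to show that the kernel of the first map surjects onto $\pi_1(\mathcal Q)$. Its image is a normal subgroup, and $\pi_1(\mathcal Q)$ is normally generated by a meridian of the discriminant of quartics.

The sections with singular restriction to $\Xi$ form an irreducible hypersurface. It differs from the complement of $\cU$, since a generic section of the form $\sigma'\sigma_0^{10}$ is singular but has a smooth restriction. A small meridian at a generic point of this hypersurface is thus contractible in $\cU$, and it maps to a meridian in $\mathcal Q$.
\end{proof}

Fix a K\"ahler form $\omega_X$, endow $X\times\T^2$ with $\omega_X+d\theta\wedge d\theta'$, and let
$$
Y=\{(x,\theta,\theta')\in X\times\T^2\ ;\ s_\theta(x)=0\},\qquad Y_\Xi=Y\cap(\Xi\times\T^2).
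$$
The manifold $Y$ is the product of a circle with a mapping torus of $S$, on which $\omega_X^2\wedge d\theta$ is a volume form. Hence $Y$ is symplectic. For the same reason, $Y_\Xi$ is a symplectic submanifold of codimension $2$.

Let $C=S\cap\Xi$, a curve of genus $3$. A contraction of the loop of quartics gives an isotopy from $Y_\Xi$ to $C\times\T^2$ through symplectic submanifolds of $\Xi\times\T^2$. By Moser's theorem, $Y_\Xi$ is symplectomorphic to the product $C\times\T^2$, compatibly up to homotopy with the inclusions in $\Xi\times\T^2$. Its normal bundle in $Y$ is the pullback of $\mathcal O_\Xi(-1)$, so it is isomorphic to the pullback of a bundle of degree $-4$ on $C$.

Let $W$ be the complement in $Y$ of a thin open tubular neighborhood of $Y_\Xi$.

\begin{proposition}\label{prop:W}
The inclusion in $X\times\T^2$ induces an isomorphism $\pi_1(W)\simeq G\times\Z^2$, and the image of $\pi_1(\partial W)$ is $\Z^2$. For every prime $p$ and every simple $\Fp[G\times\Z^2]$-module $V$,
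$$
\sum_i\dim H_i(W;V)\leq(8\beta(G)+80)\dim V.
$$
\end{proposition}

\begin{proof}
By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 5.1]{GM}, a generic hyperplane section of the threefold $X\setminus\Xi$ has the same fundamental group as $X\setminus\Xi$. This applies to $S\setminus C$, because the pairs $(S_s,S_s\cap\Xi)$ form a fiber bundle over the connected space $\cU'$. Comparing the bundles $Y\setminus Y_\Xi$ and $(X\setminus\Xi)\times\T^2$ over $\T^2$, we get the first statement. The second one holds because $\partial W$ projects into a simply connected neighborhood of $\Xi$, and $\pi_1(\partial W)$ surjects onto $\pi_1(Y_\Xi)$.

The group $\Z^2$ acts on $V$ by scalars, and $V$ is simple over $\Fp[G]$. For $i=0,1$, we have $H_i(S;V)=H_i(G;V)$, and $H_{4-i}(S;V)$ is dual to $H_i(G;V^*)$. In degree $2$, we use Lemma \ref{lem:subquotient} and Theorem \ref{thm:eigen}. Altogether, each eigenspace of the monodromy on $\bigoplus_iH_i(S;V)$ has dimension at most $(2\beta(G)+12)\dim V$. The Wang sequences of the two circles give
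$$
\sum_i\dim H_i(Y;V)\leq4\,(2\beta(G)+12)\dim V.
$$
Finally, $H_*(Y,W;V)\simeq H_{*-2}(Y_\Xi;V)$ has total dimension at most $32\dim V$, since $C\times\T^2$ has a decomposition with $32$ cells.
\end{proof}

\subsection{Closing up}\label{sec:closing}

We use Gompf's symplectic sum \cite[Theorem 1.4]{Gompf}: two symplectic manifolds can be glued along the boundaries of tubular neighborhoods of symplectomorphic closed submanifolds of codimension $2$ with opposite normal Euler classes, and the result is symplectic. Let $\Sigma_0$ be the sphere and $\Sigma_1$ the torus, and let $\Sigma_g^\circ$ be the complement of an open disc in $\Sigma_g$.

\begin{proposition}\label{prop:closing}
For $g=0,1$, there is a closed symplectic $6$-manifold $M_g=W\cup_{\partial W}W_g$, where the smooth manifold $W_g$ does not depend on $G$. It splits as
$$
M_g=M'\cup_{\T^5}(\T^4\times\Sigma_g^\circ),
$$
where $\pi_1(M')=G$ and $\pi_1(\partial M')\to\pi_1(M')$ is trivial. In particular, $\pi_1(M_0)=G$ and $\pi_1(M_1)=G\ast\Z^2$.
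\end{proposition}

\begin{proof}
In $\T^4=\R^4/\Z^4$ with the form $dx_1\wedge dx_2+dx_3\wedge dx_4$, consider the three tori
$$
\{x_3=x_4=0\},\qquad\{x_3=\tfrac12,\ x_4=0\},\qquad\{x_1=x_2=0\}.
$$
Smoothing their two positive intersection points gives a symplectic surface $C'$ of genus $3$ and self-intersection $4$. It is disjoint from the tori
$$
T=\{x_2=\tfrac12,\ x_4=\tfrac12\},\qquad T'=\{x_2=\tfrac13,\ x_4=\tfrac12\}.
$$
After adding a small multiple of $dx_1\wedge dx_3$ to the form, $C'$, $T$ and $T'$ are all symplectic. We rescale the form so that $C'$ and $C$ have the same area.

Let $Z$ be a rational elliptic surface, with a K\"ahler form for which the fibers have area $1$. The complement of a regular fiber in $Z$ is simply connected. We define $M_g$ by summing $\T^4\times\T^2$
\begin{enumerate}
\item along $T\times\T^2$, with $T\times Z$ along the product of $T$ and a regular fiber,
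\item along $T'\times\T^2$, with $T'\times\T^2\times\Sigma_g$ along $T'\times\T^2\times\{\mathrm{pt}\}$,
\item along $C'\times\T^2$, with $Y$ along $Y_\Xi$.
\end{enumerate}
The first two sums use the product framings. The complement $W_g$ of the interior of $W$ is then independent of $G$. Let $M'$ be the complement of the interior of $T'\times\T^2\times\Sigma_g^\circ$, and write $M'=W\cup_{\partial W}W'$.

Let $J\subset\pi_1(\partial W)$ be the preimage of $\pi_1(C)\subset\pi_1(C\times\T^2)$. We claim that $J$ normally generates $\pi_1(W')$. Since $J$ contains the meridian of $C'\times\T^2$, we may fill this submanifold back in. The group $\pi_1(\T^4\setminus(T\cup T'))$ is generated by the four coordinate loops $a_i$ through the origin and by two meridians $\mu,\mu'$, with $\mu\mu'=[a_2,a_4]$. The loops $a_i$ lie on the three tori above, so they come from $\pi_1(C')$. The first sum kills $\mu$ and the factor $\pi_1(\T^2)$, and adds no generator. Then $\mu'$ dies too, which proves the claim.

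By Proposition \ref{prop:W}, $J$ has trivial image in $\pi_1(W)$. Van Kampen's theorem now shows that $\pi_1(W')$ has trivial image in $\pi_1(M')$, and that $\pi_1(M')=(G\times\Z^2)/\Z^2=G$. As $\partial M'\subset W'$, a last application of van Kampen's theorem gives $\pi_1(M_g)=G\ast\pi_1(\Sigma_g)$.
\end{proof}

\section{From homology to fixed points}\label{sec:fixed}

We now turn the homological bound of Proposition \ref{prop:W} into a bound for a chain complex, then for a function, and then for a diffeomorphism.

\subsection{Reduction of the chain complex}

The ring $R=\Z[G\times\Z^2]$ is a finite module over the central subring $\Z[\Z^2]$, which is Noetherian of dimension $3$ and has finite residue fields at its maximal ideals. We use the following two results.

\smallskip
\emph{The stable Forster--Swan theorem} \cite[Theorem B]{EE}. Let $\mathcal C$ be a finitely generated $R$-module whose localizations at the maximal ideals of $\Z[\Z^2]$ are generated by $l$ elements. If $z_1,\dots,z_m$ generate $\mathcal C$ and $m>l+3$, then there are $a_j\in R$ such that the elements $z_j+a_jz_m$, $j<m$, generate $\mathcal C$.

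\smallskip
\emph{The stable range theorem} \cite{Bass}. For $m\geq5$, the group generated by the elementary matrices is transitive on the unimodular vectors of $R^m$.

\smallskip
By Nakayama's lemma, the local hypothesis in the first statement holds as soon as $\dim(V\otimes_R\mathcal C)\leq l\dim V$ for all primes $p$ and all simple $\Fp[G\times\Z^2]$-modules $V$.

On a based free complex, a \emph{slide} is an elementary change of basis in one degree. A \emph{cancellation} is the quotient by two basis vectors $x,z$ such that $\partial x=z$.

\begin{lemma}\label{lem:complex}
Let $K$ be a finite based free $R$-complex concentrated in degrees $1$ to $5$. Let $b$ be an integer such that $\dim H_i(V\otimes_RK)\leq b\dim V$ for all $i$ and all $V$ as above. Then slides and cancellations reduce $K$ to a complex of total rank at most $15(b+4)$.
\end{lemma}

\begin{proof}
Let $c_i$ be the rank of $K_i$, and suppose that $c_i\geq c_{i-1}+b+5$ for some $i$. Let $l=c_{i-1}+b$ and $\mathcal C=K_i/\partial K_{i+1}$. For every $V$ we have
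$$
(c_i-c_{i+1})\dim V\leq\dim(V\otimes_R\mathcal C)\leq l\dim V.
$$
In particular, $c_{i+1}\geq5$. By the stable Forster--Swan theorem, after slides in degree $i$, the module $\mathcal C$ is generated by all the basis vectors but the last one, $z$. After further slides, $z$ vanishes in $\mathcal C$, so that $z=\partial x$. The vector $x$ is then unimodular, and slides in degree $i+1$ make it a basis vector. We cancel $x$ and $z$.

These moves preserve the homology with all coefficients. We repeat them until $c_i\leq c_{i-1}+b+4$ for all $i$. Then $c_i\leq i(b+4)$, and the result follows.
\end{proof}

\subsection{Functions quadratic at infinity}

The above moves cannot be realized on $M_g$ itself, where at least $d(G)$ handles of index $1$ are needed. They can after a stabilization, as in \cite{EG,Damian,OAI}. On $\CC^2$, let $Q(z)=\pi(|z_1|^2-|z_2|^2)$.

\begin{proposition}\label{prop:stable}
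There is a universal constant $\kappa_0$ such that, for $g=0,1$, there is a function $f$ on $M_g$ and a Morse function $F$ on $M_g\times\CC^2$, equal to $f+Q$ outside a compact set, with at most $120\beta(G)+\kappa_0$ critical points.
\end{proposition}

\begin{proof}
Choose a Morse function $f$ on $M_g$ for which $1$ is a regular value and $W=\{f\leq1\}$. On $W$, we take it ordered by the index, with no critical point of index $6$ and a single one of index $0$. We put the latter at level $-1$ and the others in $(0,1)$. On $W_g$, we use a function that does not depend on $G$, with $n_g$ critical points. Choose a Morse--Smale metric, and let $K$ be the handle complex over $R$ of $W$ relative to its $0$-handle. By Proposition \ref{prop:W}, Lemma \ref{lem:complex} applies to $K$ with $b=\lceil8\beta(G)\rceil+81$.

The gradient flow of $F_0=f+Q$ for the product metric preserves $|z_1z_2|$, and $F_0$ is proper on the region $\{|z_1z_2|\leq1\}$. Hence
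$$
\mathcal W=\{0\leq F_0\leq1,\ |z_1z_2|\leq1\}
$$
is a compact cobordism of dimension $10$, which is a product near its lateral boundary. In this region, a very low level of $F_0$ is diffeomorphic to $M_g\times\Sph^1\times D^2$. The level $0$ is obtained from it by crossing a single critical point of index $2$, with attaching circle $\{\mathrm{pt}\}\times\Sph^1\times\{0\}$. The fundamental group of this level is therefore $\pi_1(M_g)$.

The critical points of $F_0$ in $\mathcal W$ and the gradient lines between them all lie in $W\times\{0\}$. So $\mathcal W$ only has handles of indices $3$ to $7$, and $\mathcal W$ and all its regular levels have fundamental group $\pi_1(M_g)$. Its handle complex is $\Z[\pi_1(M_g)]\otimes_RK$, with degrees shifted by $2$.

In this range of indices, the handle addition and cancellation lemmas from the proof of the $s$-cobordism theorem apply \cite[Chapter 5]{Wall}. Every slide is realized by handle slides. If $\partial x=z$, the attaching sphere of $x$ and the belt sphere of $z$ both have codimension at least $3$ in a level of dimension $9$. The Whitney trick makes them meet exactly once, and the two handles cancel. All these moves take place away from the lateral boundary.

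We perform the moves given by Lemma \ref{lem:complex}, with coefficients mapped to $\Z[\pi_1(M_g)]$. We obtain a Morse function on $\mathcal W$, equal to $F_0$ near $\partial\mathcal W$, with at most $15(b+4)$ critical points. Its extension by $F_0$ has at most $1+15(b+4)+n_g$ critical points.
\end{proof}

\subsection{Hamiltonian diffeomorphisms}

The following lemma is a variant, with two spheres instead of four, of the construction in \cite{OAI}. We include the proof.

\begin{lemma}\label{lem:spheres}
Let $M$ be a closed symplectic manifold, $f$ a function on $M$, and $F$ a Morse function on $M\times\CC^2$ with $m$ critical points, equal to $f+Q$ outside a compact set. For spheres of suitable area, $M\times\Sph^2\times\Sph^2$ has a nondegenerate Hamiltonian diffeomorphism with exactly $4m$ fixed points.
\end{lemma}

\begin{proof}
We write $\phi_H^t$ for the Hamiltonian flow of a function $H$. On $\CC$, the flow of $\pi|z|^2$ has period $1$. Let $\Omega_a=\{\pi|z_1|^2<a,\ \pi|z_2|^2<a\}$, and choose $a$ such that $F-f-Q$ is supported in $M\times\Omega_a$. The flow of $f+Q$ preserves all the sets $M\times\Omega_{a'}$. Hence the flow of $F$ preserves those with $a'\geq a$, and
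$$
\eta_\varepsilon=\phi_{f+Q}^{-\varepsilon}\circ\phi_F^{\varepsilon}
$$
is generated by a Hamiltonian with compact support in $M\times\Omega_a$.

Give $\Sph^2$ area $5a$, and let $\rho:\Sph^2\to[0,5a]$ generate the rotation of period $1$. There are Darboux discs $\{\pi|z|^2<2a\}$ around the two poles, on which $\rho=\pi|z|^2$ and $\rho=5a-\pi|z|^2$ respectively. For $0<\varepsilon<1$, choose a function $\chi$ with $0<\chi'<1$, such that $\chi'=\varepsilon$ on $[0,2a]$ and $\chi'=1-\varepsilon$ on $[3a,5a]$. The time one map of $\chi\circ\rho$ fixes only the poles. On \emph{both} discs, it coincides with the time $\varepsilon$ map of $\pi|z|^2$.

Let $\phi_0$ be the time one map of $\varepsilon f+\chi(\rho_1)-\chi(\rho_2)$ on $M\times\Sph^2\times\Sph^2$. The products of the discs give four disjoint copies of $M\times\Omega_{2a}$. The map $\phi_0$ preserves each of them, equals $\phi_{f+Q}^\varepsilon$ there, and has no fixed point outside. Let $\phi$ be obtained by applying $\eta_\varepsilon$ in each of the four copies, followed by $\phi_0$. Then $\phi$ is Hamiltonian, equals $\phi_F^\varepsilon$ on each copy, and has no other fixed point.

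The periods of the nonconstant closed orbits of a smooth vector field in a compact set are bounded away from $0$ \cite{Yorke}. For small $\varepsilon$, the fixed points of $\phi_F^\varepsilon$ in $M\times\Omega_{2a}$ are thus the $m$ critical points of $F$. At such a point, the differential of $\phi_F^\varepsilon$ is the exponential of $\varepsilon$ times a fixed invertible matrix. It does not have the eigenvalue $1$ if $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa=480+4\kappa_0$. Since $\beta(G)\geq1$, Proposition \ref{prop:stable} and Lemma \ref{lem:spheres} give, for $g=0,1$, a nondegenerate Hamiltonian diffeomorphism of $M_g\times\Sph^2\times\Sph^2$ with at most $\kappa\beta(G)$ fixed points. For $g=0$, this manifold has fundamental group $G$.
\end{proof}

\section{Examples}

\subsection{Powers of the binary icosahedral group}

Let $I$ be the fundamental group of the Poincar\'e homology sphere. It has order $120$, satisfies $H_1(I;\Z)=H_2(I;\Z)=0$, and has a presentation with two generators and two relations.

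\begin{lemma}\label{lem:powers}
For every $N\geq1$, we have $\beta(I^N)\leq4$ and $d(I^N)\geq\log_{120}N$.
\end{lemma}

\begin{proof}
A group with $d$ generators has at most $120^d$ homomorphisms to $I$, and $I^N$ has at least $N$. This gives the second inequality.

A simple $\Fp[I^N]$-module $V$ is a tensor product of simple $\Fp[I]$-modules $V_j$, and we compute its homology by the K\"unneth formula. If $V_j$ is trivial, then $H_1(I;V_j)=H_2(I;V_j)=0$. Otherwise $H_0(I;V_j)=0$, and the presentation shows that $H_1(I;V_j)$ and $H_2(I;V_j)$ have dimension at most $2\dim V_j$. So $\sum_{i\leq2}\dim H_i(I^N;V)$ equals $1$ if all the factors are trivial. It is at most $4\dim V$ if one or two factors are nontrivial, and it vanishes in the other cases.
\end{proof}

Theorem \ref{thm:Arnold} follows by applying Theorem \ref{thm:main} to $G=I^N$ with $N=120^n$.

\subsection{The Novikov fundamental group of $M_1$}

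We recall the definitions of \cite{BGGL} for a primitive integral class $u$ on a closed manifold $M$. Let $\tilde M$ be the associated infinite cyclic cover, $\sigma$ its upward deck generator, and $\tilde M^{\leq h}$ the sublevels of a primitive of a closed form in the class $u$. Then
$$
\pi_1(\tilde M,u)=\varprojlim_{h\to-\infty}\pi_1(\tilde M/\tilde M^{\leq h}).
$$
This group is unchanged if $u$ is multiplied by a positive number. A subset generates it up to deck transformations and completion if the subgroup generated by its $\sigma$-translates has the same image as the whole group in each $\pi_1(\tilde M/\tilde M^{\leq h})$. The least cardinality of such a subset is $\mingen$.

For a finitely generated group $G$, let $(G_k)_{k\in\Z}$ be copies of $G$, and let
$$
\Pi_h=\mathop{\ast}_{k\geq h}G_k,\qquad\Pi(G)=\varprojlim_h\Pi_h.
$$
The transition maps kill the lowest factors, and $\sigma$ acts by the shift $G_k\to G_{k+1}$.

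Take $M=M_1\times\Sph^2\times\Sph^2$. Collapsing $M'$ to a point in Proposition \ref{prop:closing} defines a map $M\to\Sigma_1=\R^2/\Z^2$, which we choose so that $M'$ goes to $(\frac12,\frac12)$. Let $u$ be the pullback of the class of the first coordinate.

\begin{lemma}\label{lem:NovikovGroup}
For this class, $\pi_1(\tilde M,u)=\Pi(G)$.
\end{lemma}

\begin{proof}
The simply connected factor $\Sph^2\times\Sph^2$ plays no role. The cyclic cover of $M_1$ is obtained from the product of $\T^4$ with a cylinder having one hole at each height $k+\frac12$, by gluing a copy of $M'$ along each hole. Collapse the sublevel of an integer $h$. This kills $\pi_1(\T^4)$ and the circle of the cylinder, while the boundary of each hole dies in the corresponding copy of $M'$. By van Kampen's theorem, what remains is $\Pi_h$. These identifications are compatible with the transition maps and with the shift.
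\end{proof}

The group $\Pi(G)$ is also the Novikov fundamental group of the connected sums with a torus studied in \cite[Section 5]{BGGL}. It is proved there that $\mingen(\Pi(G))\geq2$ when $G$ is not cyclic, and the following equality is stated as an expectation.

\begin{proposition}\label{prop:Grushko}
For every finitely generated group $G$, we have $\mingen(\Pi(G))=d(G)$.
\end{proposition}

\begin{proof}
Generators of $G_0$ generate $\Pi(G)$ up to deck transformations and completion, so $\mingen(\Pi(G))\leq d(G)$. Conversely, suppose that $a_1,\dots,a_m$ generate in this sense. Let $\zeta:\Pi(G)\to\Pi_0$ be the projection, which is onto. For $l\in\Z$, let
$$
H_l=\big\langle\,\zeta(\sigma^ja_i)\ ;\ j\leq l,\ 1\leq i\leq m\,\big\rangle\subset\Pi_0.
$$
Each $a_i$ has trivial image in $\Pi_h$ for large $h$, so $\zeta(\sigma^ja_i)=1$ when $j$ is very negative. The groups $H_l$ are thus finitely generated, and
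$$
d(H_l)\leq d(H_{l-1})+m.
$$

Their union is $\Pi_0$, so $G_0\subset H_l$ for some $l$. As $G_0$ is a free factor of $\Pi_0$, the Kurosh subgroup theorem \cite{LS} gives a splitting $H_l=G_0\ast H'$. Consider the endomorphism of $\Pi_0$ that kills $G_0$ and shifts the other factors down. It maps $\zeta(a)$ to $\zeta(\sigma^{-1}a)$ for every $a$. It therefore maps $H_l$ onto $H_{l-1}$, and hence $H'$ onto $H_{l-1}$. By Grushko's theorem,
$$
d(H_l)=d(G)+d(H')\geq d(G)+d(H_{l-1}).
$$
Comparing the two inequalities, we get $m\geq d(G)$.
\end{proof}

\subsection{Comparing closed $1$-forms and symplectic isotopies}

\begin{proof}[Proof of Theorem \ref{thm:Novikov}]
Take $G=I^N$ with $N=120^n$, and $(M,u)$ as in Lemma \ref{lem:NovikovGroup}. By Proposition \ref{prop:Grushko} and Lemma \ref{lem:powers}, $\mingen(\pi_1(\tilde M,u))=d(G)\geq n$.

The proof of Theorem \ref{thm:main}, for $g=1$, gives a nondegenerate Hamiltonian diffeomorphism $\phi$ of $M$ with at most $4\kappa$ fixed points. Compose it with the time $t$ flow of the symplectic vector field dual to a closed form in the class $u$. The result is the endpoint of an isotopy of flux $tu$. For small $t$ it is $C^1$-close to $\phi$, so it is nondegenerate and has the same number of fixed points.
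\end{proof}

By \cite[Theorem 1.1]{BGGL}, every Morse $1$-form in the class $tu$ on these manifolds has at least $n$ zeros of index $1$. An isotopy with the same flux can nevertheless have no more than $4\kappa$ fixed points in total.

\begin{thebibliography}{99}

\bibitem{AB} M. Abouzaid and A. J. Blumberg, \emph{Arnold conjecture and Morava K-theory}, arXiv:2103.01507.

\bibitem{BX} S. Bai and G. Xu, \emph{Arnold conjecture over integers}, arXiv:2209.08599.

\bibitem{Bak} A. Bak, \emph{K-theory of forms}, Ann. of Math. Studies 98, Princeton Univ. Press, 1981.

\bibitem{Barraud} J.-F. Barraud, \emph{A Floer fundamental group}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018); arXiv:1404.3266.

\bibitem{BG} J.-F. Barraud and A. Gadbled, \emph{Floer-Novikov fundamental group and small flux symplectic isotopies}, arXiv:2111.06151.

\bibitem{BGGL} J.-F. Barraud, A. Gadbled, R. Golovko and H. V. L\^e, \emph{Novikov fundamental group}, arXiv:1710.10353.

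\bibitem{Bass} H. Bass, \emph{K-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964), 5--60.

\bibitem{Beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem{BK} K. Blakey and R. Krutowski, \emph{On the strong Arnold conjecture for Grassmannians}, arXiv:2611.09694.

\bibitem{CGK} J. Cossey, K. W. Gruenberg and L. G. Kov\'acs, \emph{The presentation rank of a direct product of finite groups}, J. Algebra 28 (1974), 597--603.

\bibitem{Damian} M. Damian, \emph{On the stable Morse number of a closed manifold}, Bull. London Math. Soc. 34 (2002), 420--430.

\bibitem{DRG} G. Dimitroglou Rizell and R. Golovko, \emph{The number of Hamiltonian fixed points on symplectically aspherical manifolds}, arXiv:1609.04776.

\bibitem{Ebeling} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984), 85--99.

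\bibitem{EbelingSurvey} W. Ebeling, \emph{Distinguished bases and monodromy of complex hypersurface singularities}, arXiv:1905.12435.

\bibitem{EE} D. Eisenbud and E. G. Evans, \emph{Generating modules efficiently: theorems from algebraic K-theory}, J. Algebra 27 (1973), 278--305.

\bibitem{Ekedahl} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem{EG} Y. Eliashberg and M. Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998), 27--118.

\bibitem{Floer} A. Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. 120 (1989), 575--611.

\bibitem{Gompf} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

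\bibitem{Jiao} H. Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

\bibitem{Lamotke} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981), 15--51.

\bibitem{LO} H. V. L\^e and K. Ono, \emph{Symplectic fixed points, the Calabi invariant and Novikov homology}, Topology 34 (1995), 155--176.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{OP} K. Ono and A. Pajitnov, \emph{On the fixed points of a Hamiltonian diffeomorphism in presence of fundamental group}, arXiv:1405.2505.

\bibitem{OAI} OpenAI, \emph{A nondegenerate counterexample to the Morse-number Arnold bound}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Hamiltonian fixed points below the stable Morse number in dimension twenty-two}, preprint, October 2026, \url{https://github.com/openai/math}.

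\bibitem{Serre} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

\bibitem{Wall} C. T. C. Wall, \emph{Differential topology}, Cambridge Stud. Adv. Math. 156, Cambridge Univ. Press, 2016.

\bibitem{Yorke} J. A. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969), 509--512.

\end{thebibliography}

\end{document}
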